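\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\DSICsm}{\mathsf{DSIC_{SM}}}
\newcommand{\MECH}{\mathrm{MECH}}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\type}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Settling Deterministic Dominant Strategy Mechanism Design\\ for Submodular Bidders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how well deterministic \emph{dominant-strategy incentive-compatible} (DSIC) mechanisms can approximate welfare in combinatorial auctions with submodular bidders. With $n$ bidders, $m$ items and $2^\gamma$ bits of communication per bidder, the best ratio of an individually rational mechanism with no negative transfers is $\Theta(\min\{n,\sqrt{m/\gamma}\})$. In particular, with polynomial communication and many bidders it is $\Theta(\sqrt{m/\log m})$, and the maximal-in-range mechanism of~\cite{QW24} is optimal. The previous lower bound was $\Omega((m/\gamma)^{1/7})$~\cite{Qiu26}.

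Our lower bound holds even for sums of matroid rank functions that are within a factor $1-1/m$ of additive. For these valuations, one round of singleton value queries finds a $1-1/m$ fraction of the optimal welfare, and for exactly additive valuations a DSIC mechanism finds all of it. Earlier hardness-of-approximation results for many-bidder DSIC auctions reduce from simultaneous algorithms, and so cannot detect this phenomenon. We instead show that a good mechanism can be forced to leave one item effectively unsold while its value is raised step by step.
\end{abstract}

\section{Introduction}

A combinatorial auction divides a set $M=[m]$ of items among $n$ bidders. Bidder $i$ privately knows a monotone valuation $v_i:2^M\to\mathbb{R}_+$, and the auctioneer wants disjoint bundles $S_1,\dots,S_n$ of large welfare $\sum_i v_i(S_i)$. A valuation is too long to write down, so the auctioneer must economize on communication. It is also private, so the bidders must be given a reason to answer honestly.

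For submodular bidders, each requirement is easy to meet alone. Polynomial communication suffices for a constant approximation, and the VCG mechanism is truthful and optimal if communication is free. For both at once, the best deterministic guarantee has barely moved in twenty years: it was $O(\sqrt m)$ in~\cite{DNS10} and is now $O(\sqrt{m/\log m})$~\cite{QW24}. Both mechanisms run VCG over a restricted set of allocations. A central question of algorithmic mechanism design is whether anything does better.

\subsection{Notions of Truthfulness}

An interactive mechanism is \emph{truthful} if honest play is optimal for a bidder whenever the others play honestly for some valuations. It is \emph{DSIC} if honest play is optimal against arbitrary strategies of the others. The mechanisms of~\cite{DNS10,QW24} have a single round and are DSIC.

Dobzinski, Ron and Vondr\'ak~\cite{DRV22} proved the first polynomial hardness of approximation for deterministic DSIC auctions, for general valuations. They asked for the right ratio for submodular valuations and the neighboring classes. Qiu~\cite{Qiu26} proved the first such bounds there: with $2^\gamma$ communication the ratio is $\Omega((m/\gamma)^{1/7})$ for gross substitutes, hence for submodular valuations, and $\Omega((m/\gamma)^{1/5})$ for XOS valuations.

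Both papers turn a DSIC mechanism into a simultaneous algorithm. Since simultaneous algorithms attain $\tilde O(m^{1/3})$ for all subadditive valuations~\cite{DNO14}, that method cannot reach $\sqrt m$. Qiu points out this barrier and leaves open whether the square root is the truth.

\subsection{Results}

We show that it is. Let $\DSICsm(n,m,\gamma)$ be the best approximation ratio for submodular valuations of a deterministic, individually rational (IR), no-negative-transfers (NNT), DSIC mechanism in which each bidder sends at most $2^\gamma$ bits.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that for all $n$ and all $\gamma\in[C\log m,m]$,
\[
\DSICsm(n,m,\gamma)\quad=\quad\Theta\big(\min\{n,\sqrt{m/\gamma}\}\big).
\]
\end{theorem}

The upper bound is the better of a second-price auction for $M$ and the mechanism of~\cite{QW24}. Our contribution is the lower bound, which holds for a far smaller class. Call a valuation \emph{nearly additive} if it is a non-negative combination of matroid rank functions and
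\[
v(M)-v(M\setminus\{j\})\quad\ge\quad(1-1/m)\,v(\{j\})\qquad\text{for all }j\in M.
\]
In other words, it is a matroid rank sum of curvature at most $1/m$.

\begin{theorem}\label{thm:lower}
Let $\gamma\in[\log m,m]$. Every deterministic, IR, NNT, DSIC mechanism for nearly additive valuations in which each bidder sends at most $2^\gamma$ bits has approximation ratio $\Omega(\min\{n,\sqrt{m/\gamma}\})$.
\end{theorem}

The upper bounds hold for all subadditive valuations, so Theorem~\ref{thm:lower} settles every class that contains the nearly additive valuations and is contained in the subadditive ones.

There is nothing algorithmically hard about this class. A nearly additive valuation satisfies $(1-1/m)\sum_{j\in S}v(\{j\})\le v(S)\le\sum_{j\in S}v(\{j\})$, so giving each item to the bidder with the highest value for it is a $(1+o(1))$-approximation. For additive valuations, separate second-price auctions are DSIC and optimal. Thus a multiplicative perturbation of $1/m$ moves the optimal DSIC ratio from $1$ to the worst value it takes on the whole complement-free hierarchy.

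Our results do not apply to mechanisms that are only truthful, and they do not improve the bound of~\cite{Qiu26} for gross substitutes.

\subsection{Technical Highlights}

\paragraph{Why a tiny perturbation matters.}
Suppose that each item is offered to its highest bidder at the second-highest singleton value, as in~\cite{FF20}. If the top two values are close, the winner may decline, because his marginal value given his other purchases is slightly below his singleton value. The item cannot simply be offered to the runner-up, who might then try to influence those other purchases. So it is wasted. We show that every good DSIC mechanism has this flaw, and that the wasted item can be made to dominate the welfare.

\paragraph{Hidden bundles.}
Each bidder values a private set of items and a pool shared by everybody, without knowing which is which. On top of this additive part he has an exponentially large table of tiny bonuses. We draw the bonuses from a geometric distribution. This has a useful consequence: for all but $2^{O(\gamma)}$ bundles, a short message is also consistent with a \emph{strictly larger} bonus on that bundle. We call such bundles hidden. The few remaining bundles are each split roughly evenly between private and pool items, so they cannot all be awarded at once. Any good allocation therefore gives somebody a hidden bundle.

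\paragraph{Stalling a special item.}
We add a special item $\dagger$. Take a bidder who receives a hidden bundle, and raise his value for $\dagger$ until he just prefers to buy it. With a larger bonus on the hidden bundle he would send the same first message and decline $\dagger$. We prove that in this case $\dagger$ cannot be passed to another bidder who values it highly. The approximation guarantee must then be met with the other items, so some other bidder receives a hidden bundle, and we repeat the step with him. Every step raises a value for $\dagger$, and the process never gets stuck. This is absurd, because a very valuable item cannot go unsold.

\paragraph{Controlling later rounds.}
The mechanism may be interactive, so it could try to reassign $\dagger$ after the first round. Dominance says that a type whose neighbor sends a different message has essentially the same utility however the others continue. We call such types anchors, and find one for each bidder. Anchors show that $\dagger$ can be reassigned only to a bidder who is almost exactly indifferent to it. A random offset in each bidder's grid of values rules that out.

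\subsection{Related Work}

\paragraph{Dominant strategies.}
The contingent-strategy argument in Lemma~\ref{lem:contingent} is due to~\cite{RSTWZ21,DRV22}. From~\cite{Qiu26} we take the special item and the method of finding a node at which bidders must signal their value for it; Section~\ref{sec:node} adapts that argument. The idea of comparing a bidder with a counterfactual one who sends the same message but likes a bundle more also appears there, as amplification. In~\cite{Qiu26} the change is a doubling and yields a welfare guarantee. Here it is negligible for welfare and serves only to flip a decision about $\dagger$. The choice of bonus distribution and the stalling process are, to our knowledge, new.

\paragraph{Simultaneous auctions.}
Hiding private items among shared ones is a standard device in simultaneous lower bounds~\cite{DNO14,Assadi17}. Our version is easy for a referee, who can intersect the bidders' sets. What is hard is for a bidder to name in advance the bundle he should receive.

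\paragraph{Deterministic truthful mechanisms.}
Lower bounds near $\sqrt m$ were known for maximal-in-range mechanisms~\cite{QW24}, improving~\cite{DSS15}, and in the value query and computational models~\cite{DV16}. For arbitrary truthful mechanisms, the taxation framework~\cite{Dob16} has led to constant-factor communication separations~\cite{AKSW20,RTWZ24}.

\paragraph{Randomization and nearly additive valuations.}
Randomization helps enormously. There is a universally truthful $O((\log\log m)^2)$-approximation for submodular bidders~\cite{AKS21}, and a truthful-in-expectation $e/(e-1)$-approximation for matroid rank sums~\cite{DRY11}. The robustness of algorithmic welfare guarantees under small perturbations, including bounded curvature, is studied in~\cite{RTV17}.

\section{Preliminaries}

Logarithms are binary. A mechanism has ratio $\rho$ if on every profile its welfare is at least $1/\rho$ times the optimum.

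\subsection{Communication Model}

Values are floating-point numbers with $O(m)$ bits: they have the form $2^\sigma r$ for integers $|\sigma|\le 2^{m+1}$ and $0\le r\le 2^{4m}$. As in~\cite{Qiu26}, the range is doubly exponential. Our mantissa has $O(m)$ bits where that paper's has $O(\log m)$.

A mechanism is a protocol tree in the blackboard model. At each internal node the bidders send messages simultaneously, and different tuples of messages lead to different children. Each leaf specifies an allocation and payments. Along any path, each bidder sends at most $2^\gamma$ bits. A \emph{strategy} chooses a message at every node, and the mechanism prescribes a strategy for each valuation. We also call valuations \emph{types}.

\subsection{Truthful Mechanisms}

A bidder who receives $S$ and pays $p$ has utility $v(S)-p$. The mechanism is \emph{DSIC} if the prescribed strategy maximizes utility against every choice of strategies by the others. It is \emph{IR} if utilities are non-negative when everyone follows a prescribed strategy, and \emph{NNT} if payments are non-negative.

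Given the types $v_{-i}$ of the others, the \emph{menu} of bidder $i$ is the set of pairs $(S,p)$ that he obtains for some type. In a DSIC mechanism every type $v_i$ obtains a pair in the menu that maximizes its utility. We write $U(v_i,v_{-i})$ for this utility.

\begin{theorem}[\cite{QW24}, Theorem 1.2]\label{thm:QW}
For $\kappa=\Omega(\log m)$, there is a maximal-in-range mechanism for subadditive valuations with ratio $O(\sqrt{m/\kappa})$ that uses $2^{O(\kappa)}$ simultaneous value queries.
\end{theorem}

With Clarke payments, such a one-round mechanism is DSIC, IR and NNT.

\subsection{Matroids and Concentration}

We use sparse paving matroids (see~\cite{Knuth74}) and Hoeffding's bound for sampling without replacement.

\begin{fact}\label{fact:paving}
Let $1\le r<m$, and let $\mathcal X$ be a family of $r$-subsets of $M$, any two of which share at most $r-2$ items. Then $S\mapsto\min\{|S|,r\}-\One(S\in\mathcal X)$ is a matroid rank function.
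\end{fact}

\begin{fact}[\cite{Hoeffding63}]\label{fact:hoeffding}
If $B$ is a uniformly random subset of $F$ of size $|F|/2$ and $P\subseteq F$, then $\Pr[|P\cap B|\le|P|/4]\le e^{-|P|/8}$.
\end{fact}

\section{Hard Instances with Hidden Bundles}\label{sec:instances}

Throughout the proof we use the parameters
\[
k=\min\big\{n-1,\lfloor\sqrt{m/\gamma}\rfloor\big\},\qquad a=\Big\lfloor\frac{m-1}{k+1}\Big\rfloor,\qquad \varepsilon=\mu^{-5},\qquad \eta=2^{-3m},
\]
where $\mu$ is the power of two in $[m,2m)$. We assume that $k$ exceeds a sufficiently large constant, since otherwise Theorem~\ref{thm:lower} is trivial. Then $m$ is large as well, $\gamma\le m/4$, and $k\gamma\le m/k\le 2a$.

Item $m$ is the \emph{special item}, denoted $\dagger$. Let $M'=M\setminus\{\dagger\}$.

\subsection{The Valuations}

A \emph{table} $h$ assigns a number $h(S)\in\{0,\dots,m\}$ to each non-empty $S\subseteq M'$. We first realize an arbitrary table within a matroid rank sum, using the codes of Graham and Sloane~\cite{GS80}. For $r\in[m-1]$ and $c,\ell\in[m]$, let
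\[
\mathcal X_{r,c,\ell}\quad=\quad\Big\{S\subseteq M' : |S|=r,\ \ \textstyle\sum_{j\in S}j\equiv c\pmod m,\ \ h(S)<\ell\Big\}.
\]
Exchanging one item for another changes the sum modulo $m$, so Fact~\ref{fact:paving} applies to each of these families. Let $q_h$ be the sum of the resulting rank functions, of which there are fewer than $m^3$. Then
\[
q_h(S)\quad=\quad m^2\sum_{r=1}^{m-1}\min\{|S|,r\}\ -\ \begin{cases}m-h(S)&\emptyset\ne S\subseteq M',\\ 0&\text{otherwise.}\end{cases}
\]
For a set $F\subseteq M'$ of size $2a$, a table $h$ and a multiplier $\lambda\in[1,2]$, define
\[
x_{F,h,\lambda}(S)\quad=\quad\lambda|S\cap F|+|S|/\mu+\varepsilon\, q_h(S).
\]
For a valuation $x$ and $y\ge0$, let $\type{x}{y}$ be the valuation $S\mapsto x(S)+y\cdot\One(\dagger\in S)$.

\begin{lemma}\label{lem:valuations}
Let $x=x_{F,h,\lambda}$.
\begin{enumerate}
\item $\type{x}{y}$ is nearly additive for every $y\ge 0$.
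\item $\lambda|S\cap F|\le x(S)\le\lambda|S\cap F|+2|S|/m$. In particular $x(M)\le 6a$.
\item Increasing $h(S)$ by one increases $x(S)$ by $\varepsilon$. The value of a bundle containing $\dagger$ does not depend on $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
The valuation $\type{x}{y}$ is an additive function with all weights at least $1/\mu$, plus $\varepsilon q_h$. Additive functions are matroid rank sums. Every marginal value of $\varepsilon q_h$ lies between $0$ and $\varepsilon m^3\le 1/(\mu m)$. This gives (1) and (2), and (3) follows from the formula for $q_h$.
\end{proof}

\subsection{Hidden Bundles Are Unavoidable}

Choose disjoint sets $B,A_1,\dots,A_k\subseteq M'$ of size $a$ uniformly at random, and put $F_i=B\cup A_i$. Independently choose tables $h_1,\dots,h_k$ with independent entries, where
\[
\Pr[h_i(S)=\ell]=2^{-\ell-1}\quad(0\le\ell<m),\qquad\qquad\Pr[h_i(S)=m]=2^{-m}.
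\]
Let $\Lambda=2^\gamma\mu^{13}$. For each $i\in[k]$ fix a \emph{signature} function $\sig_i(F,h)$ that takes at most $2^\Lambda$ values for each $F$. In Section~\ref{sec:hardness} it will record first messages of a mechanism.

\begin{definition}[Hidden and Visible]
A non-empty bundle $S\subseteq M'$ is \emph{hidden} for bidder $i$ if there is a table $h$ with $\sig_i(F_i,h)=\sig_i(F_i,h_i)$ and $h(S)>h_i(S)$. We denote the lexicographically first such table by $h_i^S$. All other subsets of $M'$ are \emph{visible} for $i$.
\end{definition}

\begin{lemma}\label{lem:few}
With probability at least $1-1/(10k)$, bidder $i$ has at most $2^{28\gamma}$ visible bundles.
\end{lemma}
\begin{proof}
Condition on $F_i$, and let $Z$ be the number of non-empty visible bundles. Consider a class $\mathcal C$ of all tables with a given signature, and let $c(S)=\max_{h\in\mathcal C}h(S)$. If $h_i\in\mathcal C$, then $h_i(S)\le c(S)$ for all $S$, and $Z$ counts the bundles where equality holds. By independence,
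\[
\E\big[2^Z\cdot\One(h_i\in\mathcal C)\big]\quad\le\quad\prod_S\Big(\Pr[h_i(S)<c(S)]+2\Pr[h_i(S)=c(S)]\Big).
\]
A factor with $c(S)<m$ equals $(1-2^{-c(S)})+2^{-c(S)}=1$. A factor with $c(S)=m$ equals $1+2^{-m}$. There are fewer than $2^{m-1}$ factors, so the product is at most $2$.

Summing over classes gives $\E[2^Z]\le2^{\Lambda+1}$. By Markov's inequality, $Z<\Lambda+\log(20k)$ with probability at least $1-1/(10k)$. In that case $Z+1\le2\Lambda\le2^{28\gamma}$, because $\gamma\ge\log m$.
\end{proof}

\begin{proposition}\label{prop:visible}
With probability at least $4/5$, the following holds. Whenever $I\subseteq[k]$ and $(S_i)_{i\in I}$ are disjoint bundles with $S_i$ visible for $i$, we have for all multipliers $\lambda_i\in[1,2]$ that
\[
\sum_{i\in I}x_{F_i,h_i,\lambda_i}(S_i)\quad\le\quad1100a.
\]
\end{proposition}
\begin{proof}
The visible bundles of $i$ are determined by $F_i$ and $h_i$. Conditioned on these, $B$ is a uniformly random half of $F_i$. By Fact~\ref{fact:hoeffding}, a fixed $S$ with $|S\cap F_i|\ge256\gamma$ has $|S\cap B|\le|S\cap F_i|/4$ with probability at most $e^{-32\gamma}$. Also $2^{28\gamma}e^{-32\gamma}\le1/(10k)$. So by Lemma~\ref{lem:few} and a union bound, with probability at least $4/5$ every bidder $i$ and every $S$ visible for $i$ satisfy
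\[
|S\cap F_i|\quad\le\quad4|S\cap B|+256\gamma.
\]
For disjoint visible bundles this gives $\sum_i|S_i\cap F_i|\le4a+256k\gamma\le516a$. By Lemma~\ref{lem:valuations}(2), their total value is at most $1032a+2$.
\end{proof}

By comparison, giving $A_i$ to bidder $i$ for every $i$ yields welfare at least $ka$.

\section{DSIC Hardness of Approximation}\label{sec:hardness}

Suppose for contradiction that $\MECH$ is a mechanism as in Theorem~\ref{thm:lower} with ratio $\rho<k/2300$. Give all but $k+1$ bidders the zero valuation and have them follow their prescribed strategies. What remains is a deterministic, IR, NNT, DSIC mechanism with ratio $\rho\le\mu$ for $k+1$ bidders. After we contract the nodes at which nobody has a choice, its tree has depth at most $(k+1)2^\gamma$.

\subsection{The Valuation Class}

Put $Y_0=8a$ and $Y_1=\mu^7$. Let $\calT$ consist of the types $\type{x}{y}$ where $y\in[Y_0,Y_1]$, $x$ is either zero or some $x_{F,h,\lambda}$, and both $y$ and $\lambda$ are multiples of $\eta$. For an integer $|\sigma|\le2^m$, the type $2^\sigma\type{x}{y}$ has \emph{scale} $\sigma$ and \emph{weight} $2^\sigma y$. All these types are nearly additive and representable. Note that $x(M)\le\frac34y$.

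For the menu that $v_{-i}$ presents to bidder $i$, define
\[
J(x,v_{-i})=\max_{(S,p):\,\dagger\notin S}\big(x(S)-p\big),\qquad\qquad K(x,v_{-i})=\max_{(S,p):\,\dagger\in S}\big(x(S)-p\big),
\]
with $\max\emptyset=-\infty$. Then
\begin{equation}\label{eq:utility}
U(\type{x}{y},v_{-i})\quad=\quad\max\{J(x,v_{-i}),\ K(x,v_{-i})+y\}.
\end{equation}
The bidder receives $\dagger$ if the second term is strictly larger, and does not if it is strictly smaller.

\subsection{Finding an Informative Node}\label{sec:node}

\begin{lemma}\label{lem:node}
After dividing all values and payments by a suitable power of two, the following holds. There are a node $\calN$, a bidder, and two scaled types $w_1,w_2$ with weights in $[\mu^5,4\mu^5)$ such that
\begin{enumerate}
\item every profile of types from $\calT\cup\{w_1,w_2\}$ reaches $\calN$, and
\item this bidder sends different messages at $\calN$ with $w_1$ and with $w_2$.
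\end{enumerate}
\end{lemma}
\begin{proof}
Let $I_d$ be the set of integers $\sigma$ with $|\sigma|\le2^m-dm$. We walk down from the root, maintaining that all profiles with scales in $I_d$ reach the current node at depth $d$. Since $d\le(k+1)2^\gamma$, the set $I_{d+1}$ is non-empty.

The current node is not a leaf. Indeed, if one bidder has $\type{0}{Y_1}$ and all others have $\type{0}{Y_0}$, at a common scale, then that bidder must receive $\dagger$, and he can be any bidder. If each bidder sends the same message for all his types with scales in $I_{d+1}$, we move to the corresponding child.

So the walk stops at a node $\calN$ where some bidder sends different messages for two types with scales in $I_{d+1}$. Connect these types by steps that change the scale by one, change $y$ by $\eta$, or replace $x$, keeping the scale in $I_{d+1}$. Each step changes the weight by a factor of at most two, and some step changes the message. Let $w_1,w_2$ be the ends of that step, and choose the integer $\sigma_0$ so that the smaller weight lies in $[2^{\sigma_0}\mu^5,2^{\sigma_0+1}\mu^5)$. Then $\sigma_0$ is within $O(\log m)\le m$ of the scale of that type, so $\sigma_0\in I_d$. Divide by $2^{\sigma_0}$.
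\end{proof}

We use these units from now on. Call the bidder of Lemma~\ref{lem:node} bidder $0$, and number the others $1,\dots,k$. Let $\xi_i(v_i)$ be the message that bidder $i$ sends at $\calN$ with type $v_i$. Two profiles, full or partial, are \emph{equivalent} if each bidder sends the same message at $\calN$ in both.

The next lemma is our only use of dominance beyond truthfulness.

\begin{lemma}\label{lem:contingent}
Consider types in $\calT\cup\{w_1,w_2\}$. Let $v_{-i}$ and $v'_{-i}$ be equivalent, and let $\xi_i(v_i)\ne\xi_i(v_i')$. If bidder $i$ obtains $(S,p)$ on the profile $(v'_i,v'_{-i})$, then $U(v_i,v_{-i})\ge v_i(S)-p$.
\end{lemma}
\begin{proof}
Let the others play the strategies of $v'_{-i}$ after bidder $i$ has sent $\xi_i(v_i')$ at $\calN$, and those of $v_{-i}$ at all other nodes. Both profiles reach $\calN$, and the others send the same messages there in both. So by playing the strategy of $v_i$, bidder $i$ gets his outcome on $(v_i,v_{-i})$. By playing the strategy of $v'_i$, he gets $(S,p)$. The first strategy is dominant for $v_i$.
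\end{proof}

\begin{lemma}\label{lem:cheap}
Let $z\in[\mu,\mu^4]$ be an integer. If $\sum_{j\ne i}v_j(M)\le z$, then the menu of bidder $i$ has a bundle containing $\dagger$ at price at most $2\mu z$.
\end{lemma}
\begin{proof}
The type $\type{0}{2\mu z}$ must receive $\dagger$, since otherwise the welfare is at most $z<2\mu z/\rho$. By IR it pays at most $2\mu z$.
\end{proof}

\begin{proposition}\label{prop:signal}
For every $i\in[k]$ and every $\type{x}{y}\in\calT$ with $y\le\mu^3$, we have $\xi_i(\type{x}{y})\ne\xi_i(\type{x}{Y_1})$.
\end{proposition}
\begin{proof}
Suppose that the two messages agree. Give every bidder other than $0$ and $i$ the type $\type{0}{Y_0}$. Let $v^{\rm lo}_{-0}$ and $v^{\rm hi}_{-0}$ be the equivalent profiles in which $i$ has $\type{x}{y}$ and $\type{x}{Y_1}$, respectively.

The values in $v^{\rm lo}_{-0}$ total at most $2\mu^3$, so bidder $0$ can buy $\dagger$ for at most $4\mu^4$. This is less than a quarter of the weight of $w_1$ or $w_2$, and each of these types values $M'$ at no more than three quarters of its weight. By NNT, both types therefore receive $\dagger$ against $v^{\rm lo}_{-0}$. By IR, both pay less than $7\mu^5$.

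The type $w=\type{0}{8\mu^5}$ sends a different message from at least one of $w_1,w_2$. Lemma~\ref{lem:contingent} then gives $U(w,v^{\rm hi}_{-0})>0$. But on $(w,v^{\rm hi}_{-0})$ bidder $i$ must receive $\dagger$, as otherwise the welfare is at most $8\mu^5+6a<Y_1/\rho$. So bidder $0$ gets no value, and by NNT his utility is not positive.
\end{proof}

Bidder $0$ has now served his purpose. In every profile below he has type $\type{0}{Y_0}$.

\subsection{Anchors}

Fix $i\in[k]$, a set $F$ and a table $h$. Consider the following path of types. Start at $\type{x_{F,h,1}}{Y_0}$, increase $\lambda$ to $2$ in steps of $\eta$, and then increase $y$ to $Y_1$ in steps of $\eta$. By Proposition~\ref{prop:signal}, the message of bidder $i$ changes somewhere along the path.

\begin{definition}[Anchor]
The \emph{anchor} of $(i,F,h)$ is the first type on this path whose successor sends a different message.
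\end{definition}

\begin{lemma}\label{lem:anchor}
If $\alpha$ is an anchor of bidder $i$, and $v_{-i},v'_{-i}$ are equivalent profiles of types in $\calT$, then $|U(\alpha,v_{-i})-U(\alpha,v'_{-i})|\le m\eta$.
\end{lemma}
\begin{proof}
The successor $\alpha'$ satisfies $\alpha\le\alpha'\le\alpha+m\eta$ on every bundle. Let $(S,p)$ be its outcome against $v'_{-i}$. By Lemma~\ref{lem:contingent},
\[
U(\alpha,v_{-i})\quad\ge\quad\alpha(S)-p\quad\ge\quad U(\alpha',v'_{-i})-m\eta\quad\ge\quad U(\alpha,v'_{-i})-m\eta.
\]
The other direction is symmetric.
\end{proof}

\subsection{Choosing the Instance}

Draw $B$, the sets $A_i$ and the tables $h_i$ as in Section~\ref{sec:instances}. Independently, draw for each $i\in[k]$ an offset $\phi_i$, uniform among the multiples of $\eta$ in $[0,\varepsilon/4)$. The \emph{levels} of bidder $i$ are
\[
L_i\quad=\quad\{\phi_i+j\varepsilon/4\ :\ j\in\mathbb Z,\ Y_0\le j\varepsilon/4<Y_1\}.
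\]
There are at most $4\mu^{12}$ of them.

If the anchor of $(i,F,h)$ has parameters $(\lambda,y^\circ)$, define
\[
\sig_i(F,h)\quad=\quad\Big(\lambda,\ y^\circ,\ \big(\xi_i(\type{x_{F,h,\lambda}}{y})\big)_{y\in L_i}\Big).
\]
This takes at most $4m+4\mu^{12}(2^\gamma+1)\le\Lambda$ bits to write down. So Proposition~\ref{prop:visible} applies for every fixed choice of offsets.

Let $(\lambda_i,y_i^\circ)$ be the parameters of the anchor of $(i,F_i,h_i)$. For a bundle $S$ hidden for $i$, write
\[
x_i=x_{F_i,h_i,\lambda_i},\qquad\alpha_i=\type{x_i}{y_i^\circ},\qquad x_i^S=x_{F_i,h_i^S,\lambda_i},\qquad\alpha_i^S=\type{x_i^S}{y_i^\circ}.
\]
By the definition of $h_i^S$ and Lemma~\ref{lem:valuations}(3):
\begin{itemize}
\item both $\alpha_i$ and $\alpha_i^S$ are anchors;
\item $\xi_i(\type{x_i}{y})=\xi_i(\type{x_i^S}{y})$ for every $y\in L_i$;
\item $x_i^S(S)\ge x_i(S)+\varepsilon$, while $x_i^S$ and $x_i$ agree on all bundles containing $\dagger$.
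\end{itemize}

\begin{definition}[State]
A \emph{state} is a profile $b$ in which each bidder $i\in[k]$ is either raised or resting.
\begin{itemize}
\item A \emph{raised} bidder has type $\type{x_i}{y_i}$ for some level $y_i\in L_i$.
\item A \emph{resting} bidder has type $\alpha_i$ if $\lambda_i<2$, and type $\type{x_{F_i,h_i,1}}{Y_0}$ if $\lambda_i=2$.
\end{itemize}
If $t$ is raised and $S$ is hidden for $t$, then $b^{t,S}$ is the profile obtained from $b$ by replacing $x_t$ with $x_t^S$.
\end{definition}

The profiles $b$ and $b^{t,S}$ are equivalent. A resting bidder has weight $Y_0$. He also sends the same message as $\alpha_i$, because his type is $\alpha_i$ or precedes it on the path.

\begin{lemma}\label{lem:generic}
With probability at least $9/10$, the following holds for every state $b$, all distinct raised bidders $i,t$, and every $S$ hidden for $t$:
\[
\big|K(x_i,b^{t,S}_{-i})+y_i-J(x_i,b_{-i})\big|\quad>\quad m\eta.
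\]
\end{lemma}
\begin{proof}
Describe a state by listing the raised bidders and the integers $j$ that define their levels. There are at most $k^2\,2^m(4\mu^{12}+1)^k\le2^{2m}$ choices of this description together with $i,t,S$, since $k\le\sqrt m$.

Fix one choice, and condition on all the randomness except $\phi_i$. This determines $x_i$, the profile $b_{-i}$, whether $S$ is hidden for $t$, and the profile $b_{-i}^{t,S}$. So at most $2m+1$ values of $\phi_i$ violate the inequality. (If a maximum is $-\infty$, we regard the inequality as true.) The probability of these values is at most $(2m+1)\cdot4\eta/\varepsilon\le\mu^72^{-3m}$. A union bound finishes the proof.
\end{proof}

Fix an outcome of all the random choices for which the conclusions of Proposition~\ref{prop:visible} and Lemma~\ref{lem:generic} both hold. The rest of the argument is deterministic.

\subsection{Stalling the Special Item}

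\begin{definition}[Stalled State]
A state $b$ is \emph{stalled} if every raised bidder $i$ has $y_i^\circ\le y_i\le\mu^3$, and one of the following holds.
\begin{enumerate}
\item Nobody is raised. In this case we call $b$ itself the \emph{witness}.
\item There are a raised bidder $t$ and a bundle $T$ hidden for $t$ such that $t$ receives $\dagger$ on $b$, but no raised bidder receives $\dagger$ on $b^{t,T}$. In this case we call $t$ the \emph{leader} and $b^{t,T}$ the \emph{witness}.
\end{enumerate}
\end{definition}

On the witness, $\dagger$ adds at most $Y_0$ to the welfare through its weight, however high the levels are.

\begin{proposition}\label{prop:step}
For every stalled state there is a stalled state in which the levels of the raised bidders have a strictly larger sum.
\end{proposition}

Fix a stalled state $b$ with witness $v$. We prove the proposition in three steps: we find a bidder with a hidden bundle, raise him to a level at which the hidden bonus decides whether he buys $\dagger$, and show that $\dagger$ cannot be passed on when he declines.

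\begin{lemma}\label{lem:find}
There are a bidder $i\in[k]$ other than the leader and a profile $v'$ equivalent to $b$ such that $v'_i=\type{x_i}{y}$ for some $y\ge y_i^\circ$, and $i$ receives on $v'$ a bundle hidden for him.
\end{lemma}
\begin{proof}
The welfare on $v$ is at least $ka/\rho>2300a$. Set aside the leader, the recipient of $\dagger$, and bidder $0$. The leader does not receive $\dagger$, and its recipient has weight $Y_0$. So together these bidders contribute at most $6a+(6a+Y_0)=20a$.

Each remaining bidder $i$ receives a bundle $S_i\subseteq M'$ at some price $p_i$. Let $R$ be the set of remaining bidders who are resting and have $\lambda_i=2$. Any remaining bidder outside $R$ has a type $\type{x_i}{y}$ with $y\ge y_i^\circ$. If one of them receives a hidden bundle, we take $v'=v$. Otherwise they contribute at most $1100a$ by Proposition~\ref{prop:visible}. The bidders in $R$ then contribute more than $1180a$, and Lemma~\ref{lem:valuations}(2) gives
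\[
\sum_{i\in R}|S_i\cap F_i|\quad>\quad1180a-2.
\]

Obtain $v'$ from $v$ by giving each $i\in R$ the type $\alpha_i$. Then $v'$ is equivalent to $v$, and hence to $b$. For $i\in R$, IR gives $p_i\le x_{F_i,h_i,1}(S_i)$, whereas $\alpha_i$ has multiplier $2$. Therefore $U(\alpha_i,v_{-i})\ge|S_i\cap F_i|$, and by Lemma~\ref{lem:anchor},
\[
U(\alpha_i,v'_{-i})\quad\ge\quad|S_i\cap F_i|-m\eta.
\]
On $v'$, at most one member of $R$ receives $\dagger$, and his term $|S_i\cap F_i|$ is at most $2a$. By NNT, value is at least utility. So the other members of $R$ receive subsets of $M'$ of total value more than $1180a-2-2a-km\eta>1100a$. By Proposition~\ref{prop:visible}, one of these bundles is hidden.
\end{proof}

Fix $i$ and $v'$ as in Lemma~\ref{lem:find}, and let $(S,p)$ be the outcome of bidder $i$ on $v'$.

\begin{lemma}\label{lem:window}
There is a level $y'\in L_i$ with $y'>y_i^\circ$, and with $y'>y_i$ if $i$ is raised in $b$, such that against $b_{-i}$ the type $\type{x_i}{y'}$ receives $\dagger$ and the type $\type{x_i^S}{y'}$ does not.
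\end{lemma}
\begin{proof}
The pair $(S,p)$ is optimal for $v'_i$ against $v'_{-i}$. Since $\alpha_i\le v'_i$, with equality on $S$, it is optimal for $\alpha_i$ too. Hence $U(\alpha_i^S,v'_{-i})\ge U(\alpha_i,v'_{-i})+\varepsilon$. Write $u=U(\alpha_i,b_{-i})$. Applying Lemma~\ref{lem:anchor} to both anchors,
\[
U(\alpha_i^S,b_{-i})\quad\ge\quad u+\varepsilon-2m\eta\quad\ge\quad u+\varepsilon/2.
\]
Let $K=K(x_i,b_{-i})$, which also equals $K(x_i^S,b_{-i})$. Since $K+y_i^\circ\le u$, equation~\eqref{eq:utility} shows that
\begin{equation}\label{eq:gap}
J(x_i,b_{-i})\ \le\ u\qquad\text{and}\qquad J(x_i^S,b_{-i})\ \ge\ u+\varepsilon/2.
\end{equation}

The values in $b_{-i}$ total at most $\mu^4$, so $K\ge-2\mu^5$ by Lemma~\ref{lem:cheap}. Put
\[
\theta\quad=\quad u-K\quad=\quad\max\{J(x_i,b_{-i})-K,\ y_i^\circ\}.
\]
Then $\theta\ge Y_0$. By~\eqref{eq:gap} and NNT, $\theta+\varepsilon/2\le6a+2\mu^5<Y_1$. So the open interval $(\theta,\theta+\varepsilon/2)$ contains a level $y'\in L_i$. By~\eqref{eq:gap},
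\[
J(x_i,b_{-i})\quad<\quad K+y'\quad<\quad J(x_i^S,b_{-i}),
\]
which gives the two claims about $\dagger$.

Clearly $y'>y_i^\circ$. If $i$ is raised in $b$, then there is a leader, who is not $i$ and who receives $\dagger$ on $b$. So $J(x_i,b_{-i})\ge K+y_i$, and $y'>\theta\ge y_i$.
\end{proof}

Let $c$ be the state obtained from $b$ by raising $i$ to $y'$, and let $c^+=c^{i,S}$. Bidder $i$ receives $\dagger$ on $c$ and not on $c^+$.

\begin{lemma}\label{lem:nopass}
No raised bidder receives $\dagger$ on $c^+$.
\end{lemma}
\begin{proof}
Suppose that a raised bidder $j\ne i$ does. His type is $c_j=\type{x_j}{y_j}$ with $y_j^\circ\le y_j\le\mu^3$. Write
\[
J_j=J(x_j,c_{-j})\qquad\text{and}\qquad K_j=K(x_j,c^+_{-j}).
\]
Bidder $j$ does not receive $\dagger$ on $c$, because $i$ does. Since $y_j^\circ\le y_j$, it follows that $U(c_j,c_{-j})=U(\alpha_j,c_{-j})=J_j$. The profiles $c_{-j}$ and $c_{-j}^+$ are equivalent, so Lemma~\ref{lem:anchor} gives
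\[
K_j+y_j\quad=\quad U(c_j,c^+_{-j})\quad\ge\quad U(\alpha_j,c^+_{-j})\quad\ge\quad J_j-m\eta.
\]

For the other direction, note that $c_j$ receives $\dagger$ against $c^+_{-j}$, so the type $\type{x_j}{Y_1}$ strictly prefers to. It therefore obtains a pair $(S',p')$ with $\dagger\in S'$ and $x_j(S')-p'=K_j$. By Proposition~\ref{prop:signal}, it sends a different message from $c_j$. Lemma~\ref{lem:contingent} gives
\[
J_j\quad=\quad U(c_j,c_{-j})\quad\ge\quad c_j(S')-p'\quad=\quad K_j+y_j.
\]
Thus $|K_j+y_j-J_j|\le m\eta$, contradicting Lemma~\ref{lem:generic} for the state $c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
By Lemmas~\ref{lem:nopass} and~\ref{lem:valuations}(2), the welfare on $c^+$ is at most $2m+2+Y_0\le6m$. The optimal welfare is at least $y'$. Hence $y'\le6m\rho\le\mu^3$. So $c$ is stalled, with leader $i$ and witness $c^+$. By Lemma~\ref{lem:window}, its sum of levels is larger than that of $b$.
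\end{proof}

\subsection{Wrapping Up}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The state in which everybody rests is stalled. Proposition~\ref{prop:step} then yields an infinite sequence of states with strictly increasing sums of levels. There are only finitely many states, a contradiction. So $\rho\ge k/2300$ whenever $k$ exceeds an absolute constant. Since $\rho\ge1$ always, and $k+1\ge\min\{n,\sqrt{m/\gamma}\}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Nearly additive valuations are submodular, so the lower bound follows from Theorem~\ref{thm:lower}. A sealed-bid second-price auction for $M$ has ratio $n$ and uses $O(m)$ bits per bidder. For ratio $O(\sqrt{m/\gamma})$, apply Theorem~\ref{thm:QW} with $\kappa$ a small constant multiple of $\gamma$. Each answer takes $O(m)$ bits, so each bidder sends at most $2^\gamma$ bits when $\gamma\ge C\log m$.
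\end{proof}

\section{Conclusion}

For submodular bidders, no deterministic DSIC mechanism improves by more than a constant factor on running VCG in a single round over a restricted range. This holds for every number of bidders and every communication budget above a fixed polynomial, and the obstruction is already present arbitrarily close to the additive valuations. Two questions remain.

\paragraph{Gross substitutes.}
We need the freedom to place a hidden bonus on almost any bundle. Adding up polynomially many matroid rank functions provides it, but a single sparse paving matroid only lowers the values of a sparse family of bundles. We do not know whether the optimal DSIC ratio for gross substitutes is also of order $\sqrt{m/\gamma}$.

\paragraph{Truthful mechanisms.}
Dominance enters our proof only through Lemma~\ref{lem:contingent}, which prevents the special item from being passed to a second bidder after the first declines it. A mechanism that is merely truthful is not bound by that lemma. Whether such a mechanism can beat $\sqrt{m/\log m}$ with polynomial communication is not settled here. By Theorem~\ref{thm:lower}, it would have to use interaction in a way that dominant strategies forbid, even for nearly additive bidders.

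\end{document}
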